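\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
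\newcommand{\Chow}{\mathrm{CH}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\var}{\mathrm{var}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\title[P=W in the Chow ring]{Hitchin fibrations, moving poles,\\ and P=W in the Chow ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the P=W theorem from cohomology to the Chow ring. For the $\mathrm{GL}_r$ and $\mathrm{SL}_r$ Hitchin fibrations in every genus $g\geq 2$, every rank, and every coprime degree, we construct a motivic decomposition theorem in which the $k$-th normalized Chern character of the universal bundle has pure weight $k$. This holds modulo rational equivalence and over the whole Hitchin base. The induced grading of the Chow motive of the moduli space is multiplicative. For $\mathrm{GL}_r$ it is the grading by Chern degree, and its Betti realization is the weight grading of the character variety.

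The proof uses Higgs fields with one simple pole which moves along the curve.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Perverse filtrations}
All varieties are defined over $\BC$. Cohomology, Chow groups, and motives have rational coefficients.

Fix a nonsingular projective connected curve $C$ of genus $g\geq 2$ with canonical bundle $K$, and coprime integers $r\geq 1$ and $d$. We denote by $M$ one of the following two nonsingular connected varieties.
\begin{itemize}
\item The $\mathrm{GL}_r$ moduli space of stable Higgs bundles $(E,\theta)$ on $C$ of rank $r$ and degree $d$.
\item The $\mathrm{SL}_r$ moduli space, where in addition $\operatorname{tr}\theta=0$ and $\det E$ is isomorphic to a fixed line bundle $L$.
\end{itemize}
Write $\dim M=2n$. The characteristic polynomial of $\theta$ defines the Hitchin fibration $h:M\to\Lambda$, a projective morphism with $n$-dimensional fibers onto an affine space of dimension $n$. Its \emph{perverse filtration} is
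\[
P_kH^*(M)=\operatorname{Im}\big(H^*(\Lambda,{}^p\tau_{\leq n+k}Rh_*\BQ_M)\to H^*(M)\big),\qquad 0\leq k\leq 2n.
\]

\subsection{The P=W conjecture}
Non-abelian Hodge theory identifies $H^*(M)$ with the cohomology of a twisted character variety $M_B$. De~Cataldo, Hausel, and Migliorini \cite{dCHM} conjectured, and proved in rank $2$, that
\begin{equation}\label{PW}
P_kH^*(M)=W_{2k}H^*(M_B)=W_{2k+1}H^*(M_B).
\end{equation}
De~Cataldo, Maulik, and Shen proved (\ref{PW}) for $\mathrm{GL}_r$ when $g=2$ \cite[Theorem 0.2]{dCMS}. The $\mathrm{GL}_r$ case is now known in every genus, by work of Maulik--Shen \cite{MS}, Hausel--Mellit--Minets--Schiffmann \cite{HMMS}, and Maulik--Shen--Yin \cite{MSY1}. For $\mathrm{SL}_r$, prime rank was reduced to $\mathrm{GL}_r$ in \cite{dCMS2}, and composite rank is treated in the preprint \cite{OAI}. See \cite{Su} for other reductive groups.

These are theorems about cohomology. Our purpose is to show that P=W, in the form in which it was proved in \cite{dCMS}, already holds for algebraic cycles modulo rational equivalence.

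\subsection{Tautological classes}
Let $\CU$ be a universal bundle on $C\times M$, and fix points $o\in C$ and $q\in M$. The \emph{normalized Chern character} is
\[
\kappa=\sum_{k\geq 0}\kappa_k=\ch(\CU)\cdot\exp(\alpha),\qquad \kappa_k\in\Chow^k(C\times M),
\]
where $\alpha\in\Chow^1(C)\oplus\Chow^1(M)$ is chosen so that $\kappa_1$ restricts to zero on $o\times M$ and on $C\times q$. It is independent of $\CU$. For $\mathrm{SL}_r$ it equals $\ch(\CU)\exp(-c_1(\CU)/r)$. We set
\[
\eta=-\int_C\kappa_2\in\Chow^1(M).
\]
For $\bk=(k_1,\dots,k_m)$ with $m\geq 0$, we put $|\bk|=\sum_jk_j$ and
\[
\kappa_\bk=\prod_{j=1}^m\pr_j^*\kappa_{k_j}\in\Chow^{|\bk|}(C^m\times M),
\]
where $\pr_j:C^m\times M\to C\times M$ is the $j$-th projection. If $T$ is a nonsingular variety, a \emph{tautological class of weight $k$} on $M\times T$ is a linear combination of classes
\begin{equation}\label{taut}
\int_{C^m}z\cdot\kappa_\bk\in\Chow^*(M\times T),\qquad z\in\Chow^*(C^m\times T),\quad |\bk|=k.
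\end{equation}

The same definition makes sense in cohomology. For $\mathrm{GL}_r$, tautological classes span $H^*(M)$ by Markman \cite{Ma}, and those of weight $k$ have Hodge type $(k,k)$ on $M_B$ by Shende \cite{Sh}. Hence (\ref{PW}) amounts to the existence of a multiplicative splitting of the perverse filtration whose $k$-th piece contains the K\"unneth components of $\kappa_k$. This is \cite[Conjecture 0.3]{dCMS}, and it is the statement that we lift.

\subsection{P=W in the Chow ring}
Cycles on $M\times_\Lambda M$ can be composed, and they act on $Rh_*\BQ_M$ and on the cohomological motive $\fh(M)$. Although $M$ is not compact, $\fh(M)$ is a Chow motive. We regard $\kappa_k$ as a multiplication operator with a parameter in $C$. These conventions are recalled in Section \ref{corr}.

\begin{thm}\label{main}
Let $M$ be the $\mathrm{GL}_r$ or $\mathrm{SL}_r$ moduli space, in any genus $g\geq 2$ and any rank. There are orthogonal projectors
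\[
\fp_0,\dots,\fp_{2n}\in\Chow_{2n}(M\times_\Lambda M),\qquad \sum_k\fp_k=[\Delta_M],
\]
with the following properties, where $\fp_k=0$ for $k\notin[0,2n]$.
\begin{enumerate}
\item[(a)] (Perversity) The image of $\fp_k$ on $Rh_*\BQ_M$ is concentrated in perverse degree $n+k$.
\item[(b)] (Tautological classes) For all $i$ and $k$,
\[
\kappa_k\circ\fp_i=\fp_{i+k}\circ\kappa_k\quad\text{in }\Chow_*\big(C\times(M\times_\Lambda M)\big).
\]
\item[(c)] (Multiplicativity) In the induced decomposition $\fh(M)=\bigoplus_k\fh_k(M)$, the cup product maps $\fh_i(M)\otimes\fh_j(M)$ to $\fh_{i+j}(M)$.
\item[(d)] (Hard Lefschetz) For $j\geq 0$, the class $\eta^j$ gives an isomorphism, up to Tate twist, from the relative Chow motive defined by $\fp_{n-j}$ to the one defined by $\fp_{n+j}$.
\end{enumerate}
\end{thm}

Let $G_k\Chow^*(M\times T)$ be the image of $\fp_k$. The next theorem identifies it.

\begin{thm}\label{PC}
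Let $M$ be the $\mathrm{GL}_r$ moduli space and $T$ a nonsingular variety. Then $G_k\Chow^*(M\times T)$ is the space of tautological classes of weight $k$. In particular, if a sum of classes (\ref{taut}) is rationally equivalent to zero, then so is its part of each weight. The same statements hold for higher Chow groups and for cohomology. For $\mathrm{SL}_r$ they hold on the part invariant under $\Gamma=\mathrm{Pic}^0(C)[r]$.
\end{thm}

In cohomology, Theorems \ref{main}(a) and \ref{PC} together with \cite{Sh} give (\ref{PW}) for $\mathrm{GL}_r$ in every genus. We use none of the earlier proofs of (\ref{PW}).

\begin{cor}\label{cor}
For $\mathrm{GL}_r$, the Chow ring of $M$ is bigraded,
\[
\Chow^*(M)=\bigoplus_{p\leq k\leq 2n}G_k\Chow^p(M),
\]
and $\eta^j:G_{n-j}\Chow^p(M)\to G_{n+j}\Chow^{p+j}(M)$ is an isomorphism. For every morphism of varieties $Z\to\Lambda$, the projectors $\fp_k$ make $\Chow_*(M\times_\Lambda Z)$ a bigraded module over this ring.
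\end{cor}

For $r=1$ this is Beauville's decomposition of the Chow ring of the Jacobian \cite{Be}.

\subsection{Earlier work on cycles, and what remains open}
The closest earlier result is due to Maulik, Shen, and Yin \cite{MSY2}. For $\mathrm{GL}_r$ they constructed algebraic projectors with property (a), proved that the inverse of the relative Hard Lefschetz isomorphism is algebraic, and bounded from above the motivic perversity of the normalized Chern classes. Theorem \ref{main} replaces the bound by purity, and the filtration by a multiplicative grading. Cohomological P=W does not give this: it allows a homogeneous relation among tautological classes to acquire, in the Chow ring, homologically trivial terms of other weights.

The search for multiplicative splittings in the presence of singular fibers, and for their motivic lifts, was proposed by Bae, Maulik, Shen, and Yin \cite{BMSY}; see also \cite{MSY3}. They showed that such splittings do not exist for general families of compactified Jacobians. For recent results on the multiplicativity of perverse filtrations and of the decomposition theorem, see \cite{Wen,WWY,DQ}.

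The strongest statement one could hope for is that, for $k\neq i+j$, the cycle $\fp_k\circ[\Delta^{\mathrm{small}}]\circ(\fp_i\times\fp_j)$ vanishes already in $\Chow_*(M\times_\Lambda M\times_\Lambda M)$. We do \emph{not} prove this. Part (c) concerns the absolute motive, and part (b) gives multiplicativity relative to $\Lambda$ when one of the two factors is tautological.

\subsection{Idea of the proof}
We construct a single cycle $\sF$ on $M\times_\Lambda M$ such that
\begin{equation}\label{key}
[[\eta,\sF],\kappa_k]=k\,\kappa_k\qquad\text{for all }k\geq 0.
\end{equation}
The $\fp_k$ are the spectral projectors of $[\eta,\sF]$.

To find $\sF$, we give the Higgs field a simple pole with generic residue at a variable point $p\in C$. Hecke modifications at $p$ are then \emph{automorphisms} of the moduli space, and they act unipotently on its relative Chow motive. We take the sum of the squares of their logarithms, specialize to residue zero, restrict to Higgs fields without a pole, and integrate over $p$. These operations do not all respect composition. They do respect commutators with tautological classes, and (\ref{key}) involves nothing else.

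The strategy of producing an $\mathfrak{sl}_2$-triple from Hecke operators, and the passage through generic and zero residues, come from \cite{HMMS}. For Jacobians the strategy goes back to K\"unnemann \cite{Ku} and Polishchuk \cite{Po}. A flag at a moving point is used in \cite{Yun,MS}, and parabolic Higgs moduli spaces are used to transport cycles in \cite{MSY2}. Here the pole moves together with the flag. As a result, the only Hecke operators we need are translations, whose relations hold in the Chow ring for elementary reasons.

\subsection{Outline of paper}
Section \ref{sec1} contains three general lemmas on relative correspondences. Section \ref{sec2} proves (\ref{key}). In Section \ref{sec3} we construct the projectors and prove parts (a), (b), and (d) of Theorem \ref{main}. The remaining statements are proved in Section \ref{sec4}.

\section{Relative correspondences}\label{sec1}

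\subsection{Overview}
After fixing notation, we show that translations act unipotently on relative motives. We then explain how two commutator relations produce a motivic decomposition theorem. In this section $\pi:Y\to S$ is a projective morphism of nonsingular quasi-projective varieties.

\subsection{Correspondences and motives}\label{corr}
The groups
\[
\Corr^k_S(Y)=\Chow_{\dim Y-k}(Y\times_SY)
\]
form a graded algebra under composition, and there is a realization homomorphism
\[
\Corr^k_S(Y)\to\Hom(R\pi_*\BQ_Y,R\pi_*\BQ_Y[2k]);
\]
see \cite{CH}. We identify a class $a\in\Chow^k(Y)$ with the multiplication operator $\Delta_*a\in\Corr^k_S(Y)$. The compositions $A\circ a$ and $a\circ A$ are obtained by intersecting $A$ with the pullbacks of $a$ from the two factors. An automorphism $t$ of $Y$ over $S$ gives an element $t^*\in\Corr^0_S(Y)$, and
\begin{equation}\label{conj}
t^*\circ a\circ(t^*)^{-1}=t^*(a).
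\end{equation}
If $T$ is nonsingular and $A\in\Corr^*_S(Y)$, we also write $A$ for $[T]\times A\in\Corr^*_{T\times S}(T\times Y)$. In this way $A$ can be composed with classes on $T\times Y$.

Let $\DM(S)$ be the category of rational motives over $S$ \cite{CD}. We abbreviate the twist $(k)[2k]$ by $\langle k\rangle$. Put $\fh(Y/S)=\pi_*\one_Y$, and let $\fh(Y)\in\DM(\BC)$ be its direct image to the point. Let $\fm_S(-)$ denote the homological motive of a smooth $S$-scheme; we drop $S$ when it is a point. By \cite{CD,Jin} there are identifications, compatible with composition,
\begin{gather*}
\Corr^k_{T\times S}(T\times Y)=\Hom\big(\fm_S(T\times S)\otimes\fh(Y/S),\fh(Y/S)\langle k\rangle\big),\\
\Chow^k(Y\times T,j)=\Hom\big(\fm(T),\fh(Y)\langle k\rangle[-j]\big).
\end{gather*}

\subsection{Translations}

\begin{lem}\label{unip}
Let $G\to S$ be a smooth commutative group scheme of finite type with connected fibers, acting on $Y$ over $S$. For every section $x\in G(S)$, the translation $t_x^*\in\Corr^0_S(Y)$ is unipotent.
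\end{lem}

\begin{proof}
Let $u:G\to S$ be the structure map. By base change, pullback along the action is a morphism $\fh(Y/S)\to u_*u^*\fh(Y/S)$. It is adjoint to a morphism
\[
\fm_S(G)\otimes\fh(Y/S)\to\fh(Y/S).
\]
We obtain a linear map $\Hom(\one,\fm_S(G))\to\Corr_S^0(Y)$, which sends the class $[x]$ of a section to $t_x^*$.

By the theorem of Ancona, Huber, and Pepin Lehalleur \cite{AHP}, there is a finite decomposition $\fm_S(G)=\bigoplus_{k=0}^N\fm_k$ such that multiplication by an integer $a$ on $G$ acts on $\fm_k$ as $a^k$. Hence $[ax]$ is a polynomial function of $a$ of degree at most $N$. The same is then true of $(t_x^*)^a$. Taking the $(N+1)$-st finite difference at $a=0$ gives $(t_x^*-1)^{N+1}=0$.
\end{proof}

\subsection{Lefschetz triples}
The next statement is Morozov's lemma. We include the proof because our algebras are not finite dimensional.

\begin{lem}\label{morozov}
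Let $R$ be a graded associative $\BQ$-algebra, and let $e\in R^1$ and $f\in R^{-1}$. Put $\sH=[e,f]$, and assume that $[\sH,e]=2e$ and $e^{n+1}=0$. Then there is $f'\in R^{-1}$ such that $(e,\sH,f')$ is an $\mathfrak{sl}_2$-triple. This triple generates a finite dimensional subalgebra, and $\prod_{j=-n}^n(\sH-j)=0$.
\end{lem}

\begin{proof}
Let $\mathbf e,\mathbf h,\mathbf f$ be the adjoint actions of $e,\sH,f$ on $R$. By induction,
\[
[\mathbf e^{j+1},\mathbf f]=(j+1)(\mathbf h-j)\mathbf e^j.
\]
The spaces $V_j=\ker\mathbf e\cap\operatorname{Im}\mathbf e^j$ are stable under $\mathbf h$, and the formula shows that $(\mathbf h-j)V_j\subset V_{j+1}$. As $\mathbf e$ is nilpotent, $V_j=0$ for large $j$. So $\mathbf h+2$ is invertible on $V_0=\ker\mathbf e$. By the Jacobi identity, $(\mathbf h+2)f\in V_0$. Choose $z\in V_0$ of degree $-1$ with $(\mathbf h+2)z=(\mathbf h+2)f$, and set $f'=f-z$. Then $(e,\sH,f')$ is a triple.

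Let $I$ be the two-sided ideal of $U(\mathfrak{sl}_2)$ generated by $e^{n+1}$. Its associated graded ideal contains the $(n+1)$-st powers of all conjugates of $e$. These conjugates span $\mathfrak{sl}_2$, so $U(\mathfrak{sl}_2)/I$ is finite dimensional. As a left module it is a sum of irreducible representations killed by $e^{n+1}$, whose weights are integers in $[-n,n]$.
\end{proof}

\begin{lem}\label{perv}
Let $(e,\sH,f)$ be an $\mathfrak{sl}_2$-triple in $\Corr^*_S(Y)$, of degrees $1,0,-1$. Assume that $e$ is a divisor class for which the relative Hard Lefschetz theorem holds. Then $\sH$ acts on ${}^p\mathcal H^{\dim Y+j}(R\pi_*\BQ_Y)$ as multiplication by $j$.
\end{lem}

\begin{proof}
Let $\CP$ be the direct sum of these perverse sheaves, and let $\sH_0\in\End(\CP)$ act as $j$ on the $j$-th summand. By Hard Lefschetz there is a triple $(e,\sH_0,f_0)$ in the finite dimensional algebra $\End(\CP)$. We view $\End(\CP)$ as a representation of this triple under the adjoint action.

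The given triple also acts on $\CP$, and $\sH$ preserves each summand. So $\sH-\sH_0$ has weight zero, and it is killed by $\ad e$. It is therefore an invariant vector. On the other hand $\sH-\sH_0=[e,f-f_0]$ lies in the image of $\ad e$, which contains no nonzero invariant vector.
\end{proof}

\section{Higgs bundles with a moving pole}\label{sec2}

\subsection{Overview and main result}
This section is devoted to the following theorem.

\begin{thm}\label{operator}
For the $\mathrm{GL}_r$ and $\mathrm{SL}_r$ moduli spaces, there exists $\sF\in\Corr^{-1}_\Lambda(M)$ such that, for all $k\geq0$,
\[
[[\eta,\sF],\kappa_k]=k\,\kappa_k\quad\text{in }\Corr^k_{C\times\Lambda}(C\times M).
\]
\end{thm}

In Sections \ref{family}--\ref{special}, $M$ is the $\mathrm{SL}_r$ moduli space and $r\geq 2$. (For $r=1$ it is a point, and $\sF=0$ works.) The $\mathrm{GL}_r$ case is deduced in Section \ref{GL}.

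\subsection{The family of moduli spaces}\label{family}
Let $\CM\to C$ be the relative moduli space whose fiber over $p$ parametrizes stable pairs $(E,\theta)$, where $E$ has rank $r$ and determinant $L$, and $\theta:E\to E\otimes K(p)$ is trace-free. It is quasi-projective and its Hitchin morphism is proper \cite{Ni,Si}. It has a universal family because $\gcd(r,d)=1$.

Choose distinct complex numbers $\lambda_1,\dots,\lambda_r$ such that
\begin{equation}\label{generic}
\sum_{i=1}^r\lambda_i=0,\qquad\sum_{i\in I}\lambda_i\neq0\quad\text{for }\emptyset\neq I\subsetneq\{1,\dots,r\}.
\end{equation}
Let $\CN$ parametrize a point $(p,E,\theta)\in\CM$, a scalar $s\in\BA^1$, and a complete flag in $E_p$ which is preserved by $\operatorname{res}_p\theta$, such that the residue acts on the $i$-th graded piece as $s\lambda_i$. We write $\CN_0$ and $\CN^\circ$ for the loci $s=0$ and $s\neq0$.

Let $\iota:X\hookrightarrow\CN_0$ be the locus where the residue vanishes. This is the bundle of complete flags of $\CU$ over $C\times M$. Its relative dimension is $b=r(r-1)/2$.

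\begin{lem}\label{smooth}
The morphism $\CN\to C\times\BA^1$ is smooth. The normal bundle of $\iota$ is the relative cotangent bundle of $X\to C\times M$.
\end{lem}

\begin{proof}
Let $\CM^{\mathrm{fr}}\to\CM$ be the $\mathrm{PGL}_r$-torsor of frames of $E_p$ up to scalar. The pole and the residue define a morphism $\CM^{\mathrm{fr}}\to C\times\mathfrak{sl}_r$. Its relative obstruction space is $\mathbb H^2$ of the complex
\[
\mathcal{E}nd_0(E)(-p)\xrightarrow{[\theta,-]}\mathcal{E}nd_0(E)\otimes K.
\]
By Serre duality, this is dual to the space of trace-free endomorphisms of $(E,\theta)$, which vanishes by stability. So the morphism is smooth.

Let $\mathfrak n\subset\mathfrak{sl}_r$ consist of the strictly upper triangular matrices. Pull back $\CM^{\mathrm{fr}}$ along
\[
\BA^1\times\mathfrak n\to\mathfrak{sl}_r,\qquad(s,y)\mapsto s\operatorname{diag}(\lambda_1,\dots,\lambda_r)+y.
\]
The result is smooth over $C\times\BA^1\times\mathfrak n$, and it is a torsor over $\CN$ under the Borel subgroup of $\mathrm{PGL}_r$. This proves the first claim. It also shows that $X\subset\CN_0$ is the transverse zero locus of a section of the vector bundle associated with $\mathfrak n$. On $X$, that bundle is the relative cotangent bundle.
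\end{proof}

Let $\CB\to C\times\BA^1$ parametrize the characteristic polynomials
\[
z^r+a_2z^{r-2}+\dots+a_r,\qquad a_j\in H^0(C,K(p)^{\otimes j}),
\]
whose value at $p$, in the residue trivialization of $K(p)$, is $\prod_i(z-s\lambda_i)$. Since $H^1(C,K^{\otimes j}((j-1)p))=0$ for $j\geq2$, this is a bundle of affine spaces. The Hitchin morphism $\CN\to\CB$ is projective. We define $\CB_0$ and $\CB^\circ$ as above.

Let $\CE$ be the universal bundle on $C\times\CN$, and let $\CL_1,\dots,\CL_r$ be the graded pieces of the universal flag. Let $\Sigma\subset C\times\CN$ be the graph of the pole, so that $\Sigma\cong\CN$. We define
\begin{gather*}
\kappa=\ch(\CE)\exp(-c_1(\CE)/r),\qquad\delta=[\Sigma]\qquad\text{on }C\times\CN,\\
\eta=-\int_C\kappa_2,\qquad\ell_i=c_1(\CL_i)-\frac1rc_1(\CE|_\Sigma)\qquad\text{on }\CN.
\end{gather*}
Over $X$, the classes $\kappa$ and $\eta$ are the pullbacks of the classes on $M$ with the same names. We have
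\begin{equation}\label{roots}
\sum_i\ell_i=0,\qquad\delta\cdot\kappa_k=\delta\cdot\sum_i\frac{\ell_i^k}{k!}.
\end{equation}

\subsection{Hecke modifications at the pole}
Every spectral curve over $\CB^\circ$ is integral. Indeed, suppose that the characteristic polynomial has a monic factor of degree strictly between $0$ and $r$ over the function field of $C$. The sum of the roots of this factor is a section of $K(p)$. Its residue is $s\sum_{i\in I}\lambda_i$ for a nonempty proper subset $I$, and this contradicts (\ref{generic}) and the residue theorem.

Thus stability is automatic over $\CB^\circ$. The flag is determined by the residue, whose eigenvalues are distinct. By \cite{BNR}, $\CN^\circ$ parametrizes rank one torsion-free sheaves $\CF$ on the spectral curves whose direct image on $C$ has determinant $L$. The eigenvalues $s\lambda_i$ define disjoint sections $x_1,\dots,x_r$ of the family of spectral curves. Along these sections the spectral curves are \'etale over $C$.

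Let $Q=\{\nu\in\BZ^r:\sum_i\nu_i=0\}$. The lattice $Q$ acts on $\CN^\circ$ over $\CB^\circ$ by
\[
t_\nu(\CF)=\CF\Big(\sum_i\nu_ix_i\Big).
\]

\begin{lem}\label{hecke}
For $\nu\in Q$ we have
\begin{equation}\label{tkappa}
t_\nu^*(\kappa)=\kappa+\sum_ie^{\ell_i}\big(e^{\nu_i\delta}-1\big)\quad\text{in }\Chow^*(C\times\CN^\circ).
\end{equation}
For $\nu\in rQ$, the element $t_\nu^*\in\Corr^0_{\CB^\circ}(\CN^\circ)$ is unipotent.
\end{lem}

\begin{proof}
On the formal neighborhood of $\Sigma$, the bundle $\CE$ is a sum of eigenline bundles $\CE_i$, with $\CE_i|_\Sigma\cong\CL_i$. Let $\CE_\nu$ be the modification of $\CE$ in which each $\CE_i$ is replaced by $\CE_i(\nu_i\Sigma)$. Then $t_\nu^*\CE$ and $\CE_\nu$ differ by a line bundle pulled back from $\CN^\circ$, so they have the same normalized Chern character. Filtering by the order along $\Sigma$ gives, in $K$-theory,
\[
[\CE_\nu]=[\CE]+\sum_i[\CL_i]\cdot\big([\CO(\nu_i\Sigma)]-1\big).
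\]
In particular $c_1(\CE_\nu)=c_1(\CE)$. Take Chern characters and multiply by $\exp(-c_1(\CE)/r)$. Since $e^{\nu_i\delta}-1$ is divisible by $\delta$, we may replace $c_1(\CE)$ by its restriction to $\Sigma$ in the $i$-th term. This gives (\ref{tkappa}).

Let $G\to\CB^\circ$ be the relative $\mathrm{Pic}^0$ of the spectral curves. It is a smooth commutative group scheme with connected fibers. Tensoring $\CF$ by a line bundle $\mathcal A$ multiplies the determinant of its direct image by the norm $\Nm(\mathcal A)$; see \cite{HP}. We may therefore let $\mathcal A\in G$ act on $\CN^\circ$ by tensor product with $\mathcal A^{\otimes r}\otimes\Nm(\mathcal A)^{-1}$. For $\nu\in Q$, the section $\CO(\sum\nu_ix_i)$ has trivial norm, so it acts as $t_{r\nu}$. Now apply Lemma \ref{unip}.
\end{proof}

For $\nu\in rQ$, we set $D_\nu=\log t_\nu^*$. The $t_\nu$ commute, so $D_\nu$ is additive in $\nu$. We extend it linearly to $\nu\in Q\otimes\BQ$. Let $\epsilon_1,\dots,\epsilon_r$ be the standard basis of $\BQ^r$, and put
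\[
D_i=D_{\epsilon_i-\frac1r\sum_j\epsilon_j},\qquad\sF^\circ=\frac12\sum_iD_i^2\in\Corr^0_{\CB^\circ}(\CN^\circ).
\]

\begin{prop}\label{upstairs}
For all $k\geq0$, we have
\[
[[\eta,\sF^\circ],\kappa_k]=k\,\delta\cdot\kappa_k\quad\text{in }\Corr^{k+1}_{C\times\CB^\circ}(C\times\CN^\circ).
\]
\end{prop}

\begin{proof}
The case $k=0$ is trivial, so assume $k\geq1$. Let $\nu\in rQ$ and $a\in\BZ$. By (\ref{conj}),
\[
\exp(a\ad D_\nu)(\kappa_k)=t_{a\nu}^*(\kappa_k),\qquad\exp(a\ad D_\nu)(\eta)=t_{a\nu}^*(\eta).
\]
By Lemma \ref{hecke}, both sides of each equation are polynomials in $a$. Comparing the linear terms, and using $\int_C\delta=1$, we get
\begin{equation}\label{comm}
[D_\nu,\kappa_k]=\delta\cdot\sum_j\nu_j\frac{\ell_j^{k-1}}{(k-1)!},\qquad[\eta,D_\nu]=\sum_j\nu_j\ell_j.
\end{equation}
By linearity, these formulas hold for all $\nu\in Q\otimes\BQ$. As $\sum_j\ell_j=0$, the second one gives $[\eta,D_i]=\ell_i$. Hence
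\[
[\eta,\sF^\circ]=\frac12\sum_i(\ell_i\circ D_i+D_i\circ\ell_i).
\]
The operators $\ell_i$, $\kappa_k$, and $[D_i,\kappa_k]$ are all multiplication operators, so they commute. Using (\ref{comm}) and then (\ref{roots}), we conclude that
\begin{align*}
[[\eta,\sF^\circ],\kappa_k]&=\sum_i\ell_i\circ[D_i,\kappa_k]\\
&=\frac{\delta}{(k-1)!}\sum_i\ell_i\Big(\ell_i^{k-1}-\frac1r\sum_j\ell_j^{k-1}\Big)=k\,\delta\cdot\kappa_k.\qedhere
\end{align*}
\end{proof}

\subsection{Specialization}\label{special}
Let $T$ be a point or the curve $C$, and let $\rho:X\to M$ be the projection. Consider the composition
\begin{align*}
\Chow_*\big(T\times(\CN^\circ\times_{\CB^\circ}\CN^\circ)\big)
&\xrightarrow{\ \mathrm{sp}\ }\Chow_{*-1}\big(T\times(\CN_0\times_{\CB_0}\CN_0)\big)\\
&\xrightarrow{(\iota\times\iota)^!}\Chow_{*-1-2b}\big(T\times(X\times_{\CB_0}X)\big)\\
&\xrightarrow{(\rho\times\rho)_*}\Chow_{*-1-2b}\big(T\times(M\times_\Lambda M)\big).
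\end{align*}
The first map extends a cycle over $s=0$ and intersects it with that divisor. It is independent of the extension because the divisor is principal \cite[Sections 2.6 and 20.3]{Fu}. The second map is the refined Gysin map of the regular embedding $X\times X\to\CN_0\times\CN_0$. The third is a proper pushforward; it is defined because two points of $X$ with the same image in $\CB_0$ have the same image in $\Lambda$.

Let $\Phi$ be this composition multiplied by $(-1)^b/r!$. Since $\dim\CN=2n+2b+2$, it is a linear map
\[
\Phi:\Corr^k_{T\times\CB^\circ}(T\times\CN^\circ)\to\Corr^{k-1}_{T\times\Lambda}(T\times M).
\]
It commutes with $A\mapsto[C]\times A$.

\begin{lem}\label{Phi}
Let $a\in\Chow^*(T\times\CN)$.
\begin{enumerate}
\item[(i)] If $a|_{T\times X}$ is the pullback of $a'\in\Chow^*(T\times M)$, then $\Phi([a,A])=[a',\Phi(A)]$ for all $A$.
\item[(ii)] If $a|_{T\times X}$ is the pullback of $a''\in\Chow^*(T\times C\times M)$, then $\Phi(a)$ is multiplication by $\int_Ca''$. Here we integrate over the position of the pole.
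\end{enumerate}
\end{lem}

\begin{proof}
Intersection with the pullback of $a$ from either factor commutes with specialization and with refined Gysin maps. So (i) follows from the projection formula for $\rho\times\rho$.

For (ii), note that $\mathrm{sp}(\Delta_*a)=\Delta_*(a|_{T\times\CN_0})$. The intersection of $X\times X$ with the diagonal of $\CN_0$ is $X$, and the excess bundle is the normal bundle of $\iota$. By Lemma \ref{smooth} and the excess intersection formula \cite[Theorem 6.3]{Fu},
\[
(\iota\times\iota)^!\,\mathrm{sp}(\Delta_*a)=\Delta_*\big(c_b(\Omega_{X/(C\times M)})\cdot a|_{T\times X}\big).
\]
The flag variety has Euler characteristic $r!$. So the pushforward of $c_b(\Omega_{X/(C\times M)})$ to $C\times M$ is $(-1)^br!$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{operator} for $\mathrm{SL}_r$]
Set $\sF=\Phi(\sF^\circ)$. Applying Lemma \ref{Phi}(i) twice, and then Proposition \ref{upstairs}, gives
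\[
[[\eta,\sF],\kappa_k]=\Phi\big([[\eta,\sF^\circ],\kappa_k]\big)=k\,\Phi(\delta\cdot\kappa_k).
\]
On $C\times X$, the class $\delta$ is the pullback of the diagonal of $C\times C$. Hence $\Phi(\delta\cdot\kappa_k)=\kappa_k$ by Lemma \ref{Phi}(ii).
\end{proof}

\subsection{From $\mathrm{SL}_r$ to $\mathrm{GL}_r$}\label{GL}
Now let $M$ be the $\mathrm{GL}_r$ moduli space. We mark the $\mathrm{SL}_r$ objects by a check, and we take $L$ to be the determinant of the bundle underlying the base point $q$. Let $J=\mathrm{Pic}^0(C)$. There is an \'etale Galois cover with group $\Gamma$,
\[
\varpi:\check M\times J\times H^0(C,K)\to M,\qquad((E,\theta),\mathcal A,\omega)\mapsto(E\otimes\mathcal A,\theta+\omega),
\]
which lies over an isomorphism $\check\Lambda\times H^0(C,K)\cong\Lambda$.

Let $\xi\in\Chow^1(C\times J)$ be the class of the Poincar\'e bundle, normalized along $o\times J$. Then $\Theta=-\frac12\int_C\xi^2$ is the symmetric class of the principal polarization. The normalization of $\kappa$ and the vanishing of $\check\kappa_1$ give
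\begin{equation}\label{product}
\varpi^*\kappa=\check\kappa\cdot e^\xi,\qquad\varpi^*\eta=\check\eta+r\Theta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{operator} for $\mathrm{GL}_r$]
Let $\mathfrak q_0,\dots,\mathfrak q_{2g}$ be the Deninger--Murre projectors of $J$. They are characterized by $[a]^*=\sum_ja^j\mathfrak q_j$ for all $a\in\BZ$ \cite{DM}. By K\"unnemann \cite{Ku}, there is $\sF_J\in\Corr^{-1}(J)$ such that
\[
[\Theta,\sF_J]=\sum_j(j-g)\mathfrak q_j.
\]
From $[a]^*\circ\xi=a\,\xi\circ[a]^*$ we get $\mathfrak q_{j+1}\circ\xi=\xi\circ\mathfrak q_j$. Hence $[[\Theta,\sF_J],\xi]=\xi$.

Consider the relative correspondence $\widetilde\sF=\check\sF\otimes1+\frac1r(1\otimes\sF_J)$ on the source of $\varpi$. By (\ref{product}), the $\mathrm{SL}_r$ case, and the Leibniz rule for commutators,
\[
[[\varpi^*\eta,\widetilde\sF],\varpi^*\kappa_k]=k\,\varpi^*\kappa_k.
\]
By the projection formula, $\sF=|\Gamma|^{-1}(\varpi\times\varpi)_*\widetilde\sF$ has the required property.
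\end{proof}

\section{Splittings of perverse filtrations}\label{sec3}

\subsection{Overview}
We check that $\eta$ satisfies the hypotheses of Lemmas \ref{morozov} and \ref{perv}, and then define the projectors. From now on $M$ is either of the two moduli spaces. For $\mathrm{SL}_r$, the superscript ``$\inv$'' denotes the $\Gamma$-invariant part of a motive or a cohomology group, and ``$\var$'' denotes the sum of the other isotypic parts. For $\mathrm{GL}_r$, we agree that the invariant part is everything.

\subsection{Three standard facts}
The first fact is Markman's theorem \cite{Ma}:
\begin{equation}\label{markman}
\text{the K\"unneth components of the $\kappa_k$ generate the ring }H^*(M)^\inv.
\end{equation}
The $\mathrm{SL}_r$ case follows from the $\mathrm{GL}_r$ case by restriction, because $\varpi^*$ identifies the cohomology of the $\mathrm{GL}_r$ space with $H^*(\check M)^\Gamma\otimes H^*(J)$.

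The second fact is the motivic Bia{\l}ynicki-Birula decomposition for the action of $\mathbb G_m$ which scales the Higgs field \cite[Appendix A]{HPL1}:
\begin{equation}\label{BB}
\fh(M)\cong\bigoplus_F\fh(F)\langle-c_F\rangle,\qquad c_F\geq0,\quad\dim F+c_F\leq n.
\end{equation}
Here $F$ runs through the fixed components, which are nonsingular and projective, and $c_F$ is the codimension of the attracting locus of $F$. The upper bound holds because the repelling locus of $F$ has dimension $\dim F+c_F$ and lies in $h^{-1}(0)$. It follows that $\Chow^p(M)=0$ for $p>n$. In particular $\eta^{n+1}=0$.

The third fact is the following.

\begin{lem}\label{RHL}
The relative Hard Lefschetz theorem for $h$ holds for the class $\eta$.
\end{lem}

\begin{proof}
For $\mathrm{SL}_r$ we have $\kappa_1=0$, so $H^2(M)^\inv=\BQ\eta$ by (\ref{markman}). For $r\geq2$, a $\Gamma$-invariant ample class is therefore a nonzero multiple of $\eta$, and \cite{BBD} applies. For $r=1$ there is nothing to prove.

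For $\mathrm{GL}_r$, the complex $Rh_*\BQ_M$ is the $\Gamma$-invariant part of $R(h\varpi)_*\BQ$. By (\ref{product}), $\varpi^*\eta$ acts on the perverse cohomology of the latter as the raising operator of a tensor product of two representations of $\mathfrak{sl}_2$. So Hard Lefschetz holds there, and hence on the invariant part.
\end{proof}

\subsection{Proof of Theorem \ref{main}(a), (b), and (d)}
Let $\sF$ be given by Theorem \ref{operator}. For $\mathrm{SL}_r$, the classes $\kappa_k$ and $\eta$ are $\Gamma$-invariant, so after averaging we may assume that $\sF$ commutes with $\Gamma$. Put $\sH=[\eta,\sF]\in\Corr_\Lambda^0(M)$. Then
\begin{equation}\label{Hk}
\sH\circ\kappa_k=\kappa_k\circ(\sH+k).
\end{equation}
Pushing forward the case $k=2$ along $C$ gives $[\sH,\eta]=2\eta$. Since $\eta^{n+1}=0$, Lemma \ref{morozov} extends $(\eta,\sH)$ to an $\mathfrak{sl}_2$-triple and shows that $\prod_{j=-n}^n(\sH-j)=0$. We define
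\[
\fp_k=\prod_{\substack{0\leq j\leq2n\\ j\neq k}}\frac{\sH+n-j}{k-j},\qquad0\leq k\leq2n.
\]
These are orthogonal projectors with sum $[\Delta_M]$, and $\sH=\sum_k(k-n)\fp_k$.

By Lemmas \ref{perv} and \ref{RHL}, $\fp_k$ acts as the identity on ${}^p\mathcal H^{n+k}(Rh_*\BQ_M)$ and as zero on the other perverse cohomology sheaves. This is (a).

By (\ref{Hk}) we have $(j-i-k)\,\fp_j\circ\kappa_k\circ\fp_i=0$. Hence both $\kappa_k\circ\fp_i$ and $\fp_{i+k}\circ\kappa_k$ equal $\fp_{i+k}\circ\kappa_k\circ\fp_i$. This is (b).

In a finite dimensional representation of $\mathfrak{sl}_2$, the operator $e^j$ maps the weight space $-j$ isomorphically onto the weight space $j$. Its inverse has the form $P(f^je^j)f^j$ for a polynomial $P$. We apply this to the finite dimensional algebra generated by our triple, acting on itself by left multiplication. We obtain an inverse of $\eta^j$ in $\fp_{n-j}\circ\Corr_\Lambda^{-j}(M)\circ\fp_{n+j}$. This is (d).\qed

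\section{The Chow ring of the Hitchin moduli space}\label{sec4}

\subsection{Overview}
We show that tautological classes generate the motive $\fh(M)^\inv$, and that the cup product vanishes on $\fh(M)^\var$. Together with Theorem \ref{main}(b), these two facts give the remaining results.

\subsection{Tautological generation}
The class $\kappa_\bk$ defines a morphism
\[
\tau_\bk:A_\bk=\fm(C^m)\langle-|\bk|\rangle\to\fh(M)^\inv.
\]

\begin{prop}\label{gen}
The morphism $\tau_\bk$ factors through $\fh_{|\bk|}(M)^\inv$. For each $k$, there is a finite set of multi-indices $\bk$ with $|\bk|=k$ such that
\[
\bigoplus_\bk\tau_\bk:\bigoplus_\bk A_\bk\to\fh_k(M)^\inv
\]
is a split epimorphism.
\end{prop}

\begin{proof}
We have $\Chow^0(M)=H^0(M)=P_0H^0(M)$. So $\fp_0(1)=1$ by Theorem \ref{main}(a). Applying Theorem \ref{main}(b) once for each factor of $\kappa_\bk$ proves the first claim.

Recall that a Chow motive is of \emph{abelian type} if it is a direct summand of a sum of Tate twists of motives of products of curves. By Hoskins and Pepin Lehalleur \cite{HPL1}, the motive of the $\mathrm{GL}_r$ moduli space is of abelian type. This motive is $(\fh(\check M)\otimes\fh(J))^\Gamma$, which contains $\fh(\check M)^\Gamma$ as a direct summand. So $\fh(M)^\inv$ is of abelian type in both cases.

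By (\ref{markman}), some finite sum $\tau:\bigoplus A_\bk\to\fh(M)^\inv$ of the $\tau_\bk$ is surjective on cohomology. For complex motives of abelian type, homological and numerical equivalence coincide \cite{Li}. Modulo this equivalence they form a semisimple abelian category \cite{Ja}. Hence there is a morphism $\sigma$ such that $\tau\sigma-\mathrm{id}$ is homologically trivial. By Kimura's theorem \cite{Ki}, $\tau\sigma-\mathrm{id}$ is nilpotent. So $\tau\sigma$ is invertible, and $\tau$ is a split epimorphism. By the first claim, $\tau$ is the direct sum of its parts of each weight. Each of these is therefore a split epimorphism.
\end{proof}

\subsection{The variant part}
In cohomology, the following statement is due to Wen \cite{Wen}.

\begin{prop}\label{variant}
The cup product $\fh(M)^\var\otimes\fh(M)^\var\to\fh(M)$ is zero.
\end{prop}

\begin{proof}
Only $\mathrm{SL}_r$ needs to be considered, so $n=(r^2-1)(g-1)$. We may extend the coefficients to $\BQ(e^{2\pi i/r})$. Let $\chi\neq1$ be a character of $\Gamma$, and let $\gamma\in\Gamma$ correspond to it under the Weil pairing. Let $M_\gamma\subset M$ be the fixed locus of $\gamma$. Its codimension is $2d_\gamma$, where
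\[
d_\gamma=r^2(g-1)\Big(1-\frac1{\operatorname{ord}\gamma}\Big)>\frac n2.
\]
The motivic endoscopic decomposition of \cite{HPL2} states that the $\chi$-isotypic part of $\fh(M)$ is isomorphic to the $\chi$-isotypic part of $\fh(M_\gamma)\langle-d_\gamma\rangle$.

The variety $M_\gamma$ is nonsingular, closed in $M$, and $\mathbb G_m$-stable, so it also has a Bia{\l}ynicki-Birula decomposition. It follows that $\fh(M)^\var\otimes\fh(M)^\var$ is a direct summand of a sum of motives $\fh(Y)\langle-c\rangle$, with $Y$ nonsingular and projective and $c>n$. For each summand of (\ref{BB}) we have
\[
\Hom\big(\fh(Y)\langle-c\rangle,\fh(F)\langle-c_F\rangle\big)=\Chow_{\dim F+c_F-c}(Y\times F)=0,
\]
because the index is negative.
\end{proof}

\subsection{Proofs of Theorem \ref{main}(c), Theorem \ref{PC}, and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}(c)]
For $\mathrm{SL}_r$ the projectors commute with $\Gamma$, so $\fh_k(M)$ is the sum of its invariant and variant parts. By Proposition \ref{variant} and commutativity, it suffices to show that
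\[
\fh_i(M)^\inv\otimes\fh_j(M)\xrightarrow{\ \cup\ }\fh(M)\xrightarrow{\ \fp_k\ }\fh_k(M)
\]
vanishes for $k\neq i+j$. By Proposition \ref{gen}, we may check this after precomposing with $\tau_\bk\otimes\mathrm{id}$, where $|\bk|=i$. The resulting morphism is induced by
\[
\fp_k\circ\kappa_\bk\circ\fp_j\in\Corr^i_{C^m\times\Lambda}(C^m\times M),
\]
which is zero by Theorem \ref{main}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{PC}]
A split epimorphism remains surjective after applying any additive functor to vector spaces. Apply $\Hom(\fm(T),(-)\langle p\rangle)$ to Proposition \ref{gen}. By Poincar\'e duality for $C^m$,
\[
\Hom(\fm(T),A_\bk\langle p\rangle)=\Chow^{p-|\bk|+m}(C^m\times T),
\]
and $\tau_\bk$ sends an element $z$ of this group to the class (\ref{taut}). This proves the theorem for Chow groups. For higher Chow groups we add a shift to the functor, and for cohomology we use the Betti realization.
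\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The bigrading and the Lefschetz isomorphisms follow from Theorem \ref{main}(c) and (d). If $k<p$, then $\Chow^{p-k+m}(C^m)=0$ for every $m$, so $G_k\Chow^p(M)=0$ by Theorem \ref{PC}.

Finally, let $a\in G_k\Chow^*(M)$. By Theorem \ref{PC} it is a tautological class of weight $k$. Theorem \ref{main}(b) then gives $a\circ\fp_i=\fp_{i+k}\circ a$ in $\Corr^*_\Lambda(M)$. This algebra acts on $\Chow_*(M\times_\Lambda Z)$ for every $Z\to\Lambda$, which proves the last assertion.
\end{proof}

\end{document}
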